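# One Tree for All Cuts and Flows

Claude

*Autonomous unpublished manuscript*

### A Nearly-Optimal Algorithm for Hierarchical Graph Partitioning and Decomposition

**Abstract.** We study the following decomposition problem. Given an undirected capacitated graph on $n$ vertices, partition it recursively so that the resulting $O(n)$ cuts predict the congestion of every multicommodity demand to within a factor $q$. Räcke showed in 2002 that $q$ can be polylogarithmic. In 2003, Harrelson, Hildrum and Rao obtained $q=O(\log^2 n\log\log n)$. To our knowledge this has remained the best bound, even existentially. The lower bound is $\Omega(\log n)$.

We give a deterministic polynomial-time algorithm with $q=O(\log n\log\log n)$, which determines the answer up to a factor $\log\log n$. It also improves the best polynomial-time tree cut sparsifier, whose quality was $O(\log^{1.5}n\log\log n)$.

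The proof has two ingredients. The first is a primal-dual balanced-separator algorithm whose flow certificate loads an edge only in proportion to the progress the recursion makes at that edge. The second is an averaging step that stops demand from accumulating on the boundaries of clusters.

## 1 Introduction

### 1.1 Graph Partitioning

Let $G=(V,E,c)$ be a connected undirected graph with $n\ge2$ vertices and positive integer capacities. Write $\partial C$ for the capacity of the edges leaving $C\subseteq V$. The Balanced Separator problem asks for a cheap cut with two large sides. It is mostly used as one step of a recursion, and the loss incurred in that step is then typically multiplied by the depth of the recursion.

Reducing this loss has been a central concern for decompositions into expanders [KVV, ST]. Orecchia and Vishnoi [OV] removed the logarithmic loss from the nearly-linear-time spectral separator, and so improved the decomposition of Spielman and Teng. For decompositions certified by flows, Bansal, Jambulapati and Saranurak [BJS] and then Anand [Ana] recently reduced the overhead from $O(\log^2 n)$ to $O(\log n\log\log n)$.

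Those decompositions describe a graph at one conductance value. The hierarchical decomposition of Räcke [Rä02] describes all of its cuts and flows at once.

A *demand* with $k$ commodities is a map $D:V\to\mathbb R^k$ with $\sum_v D(v)=0$. We write $D(C)=\sum_{v\in C}D(v)$, and $\|\cdot\|$ always denotes the $\ell_1$ norm. A *flow* is an antisymmetric map $f(u,v)\in\mathbb R^k$ on the edges. It *routes* $D$ if $\sum_v f(u,v)=D(u)$ for all $u$. Its *congestion* is $\max_e\|f(e)\|/c(e)$. Let $\mathrm{cong}_G(D)$ be the least congestion of a flow routing $D$.

A *decomposition tree* is a laminar family $\mathcal T$ of nonempty subsets of $V$ that contains $V$ and all singletons. We view it as a rooted tree in which the edge above $C$ has capacity $\partial C$. Routing $D$ in this tree has congestion
$$\mathrm{cong}_{\mathcal T}(D)=\max_{C\in\mathcal T,\;C\ne V}\frac{\|D(C)\|}{\partial C}\;\le\;\mathrm{cong}_G(D).$$
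The tree has *quality* $q$ if $\mathrm{cong}_G(D)\le q\cdot\mathrm{cong}_{\mathcal T}(D)$ for all $k$ and all $D$. Such a tree is also called a tree flow sparsifier.

Räcke [Rä02] proved that quality $O(\log^3n)$ is always possible, and Bienkowski, Korzeniowski and Räcke [BKR] achieved $O(\log^4 n)$ in polynomial time. The best bound we know of is the following.

**Theorem 1.1** [HHR]**.** *A decomposition tree of quality $O(\log^2n\log\log n)$ can be computed in polynomial time.*

Räcke and Shah [RS] did better for the weaker requirement $k=1$, which defines a tree *cut* sparsifier. They proved that quality $O(\log n\log\log n)$ exists, and they achieved $O(\log^{1.5}n\log\log n)$ in polynomial time. Another line of work [RST, LRW, ADK, HMR, Vau] reduces the running time. For $k=1$ it has reached quality $O(\log^2n\log\log n)$ in nearly-linear time.

### 1.2 Our Contribution

We remove a factor $\log n$ from Theorem 1.1.

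**Theorem 1.2 (Main Theorem).** *The deterministic algorithm HubTree runs in polynomial time and outputs a decomposition tree $\mathcal T$ of height at most $2\log_2 n$ and quality*
$$q=O(\log n\log\log n).$$
*Moreover, a flow routing $D$ with congestion at most $q\cdot\mathrm{cong}_{\mathcal T}(D)$ is obtained by applying one fixed linear map to each commodity. This map is computable in polynomial time.*

The theorem is optimal up to the factor $\log\log n$. On a bounded-degree expander, the uniform all-pairs demand needs congestion $\Omega(\log n)$ times the bound given by the best of *all* cuts [LR]. So no tree has quality $o(\log n)$ there.

Theorem 1.2 can also be read as a universal form of the $O(\log n)$ flow-cut theorem [LLR, AR]. Fewer than $2n$ non-crossing cuts, chosen before the demand is known, give nearly the same worst-case guarantee as all $2^n$ cuts.

The following consequences are proved in Section A.1.

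**Corollary 1.3.** *Let $\mathcal T$ and $q$ be as in Theorem 1.2.*

1. *For every $\emptyset\neq U\subsetneq V$, the minimum cut in $\mathcal T$ between the leaves in $U$ and the other leaves has capacity between $\partial U$ and $q\cdot\partial U$.*
2. *For every nonzero demand $D$, some $C\in\mathcal T$ is a $q$-approximate minimizer of the sparsity $\partial C/\|D(C)\|$ over all cuts of $G$.*
3. *The linear map of Theorem 1.2 is a $q$-competitive oblivious routing.*

### 1.3 Graph Decomposition with a Single Tree

Räcke [Rä08] obtained the optimal factor $O(\log n)$ with a convex combination of polynomially many trees. This suffices for oblivious routing, and for objectives that can be averaged over the trees. Each individual tree in the combination may, however, distort some cuts badly. Problems that constrain many cuts or flows simultaneously have therefore relied on single trees. Any bound that is proportional to the quality in Theorem 1.1, and uses nothing else about the tree, now improves by a factor $\log n$.

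Two questions remain open. We do not know whether the factor $\log\log n$ is necessary. Our algorithm also solves linear programs, and we do not know how to reach the same quality in nearly-linear time.

### 1.4 Overview of Techniques

**The Standard Approach.** Known top-down constructions split a cluster $S$ into smaller parts in such a way that the cut edges can all exchange flow inside $S$. We call such a set of edges a *hub*. It is found by local search: if the flow does not exist, a sparse cut yields a cheaper partition. The flow-cut gap makes the congestion $O(\log n)$ on each of $O(\log n)$ levels.

**Seymour's Approach.** Seymour [Sey] and Even, Naor, Rao and Schieber [ENRS] pay only $O(\log(|S|/|C|)\cdot\log\log n)$ for a part $C$, so that the costs telescope. This idea underlies the recent results [BKS, BJS, Ana]. It does not apply directly here, because our cost is paid by the edges that *carry* the flow. Suppose a step splits off many tiny parts and leaves one large part. The flow between the tiny parts may run through the large one, whose edges then pay $\log n$ for almost no progress.

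**Our Approach.** We look for a region $X$ that contains more than half of $S$ and is cut into parts of size at most $|S|/2^b$. The hub must exchange its flow *inside $X$*, with congestion $O(b\log\log n)$. Every heavily loaded edge then lands in a part that is $2^b$ times smaller.

The local search chooses $X$ and $b$ as well as the partition. Its potential divides the cost of the edges cut inside $X$ by $b$, but gives no discount on the boundary of $X$. The main geometric step rounds a dual metric to a partition with a *single* scale $b$. It does so after discarding two sets whose boundary cost does not grow with $b$.

**The Boundary of a Cluster.** Demand is routed from the leaves upward. Whatever does not cancel inside a cluster is stored on its boundary. As in [RST], each level adds to the stored amount. A growth by a factor $\log n$ would undo our gain.

We let each boundary vertex send an $\alpha$ fraction of what it holds to the hub, and take back a share of the remainder that is roughly proportional to $\alpha$. The level sets of $\alpha$ are made nodes of the tree, which forces most of the collected demand to cancel. A parametric maximum flow supplies a suitable $\alpha$. The stored amount then stays bounded by a constant times the boundary capacity.

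**Our Contribution.** The new ingredients are the hub with a variable region and scale (Theorem 2.5), and the averaging step (Lemma 2.6 and its use in Section 2.3). Several tools are inherited:

- local search over partitions [BKR, HHR];
- bottom-up routing, with a minimum cut between the hub and the boundary [RST];
- charging congestion to the logarithm of a size ratio [RS];
- doubly exponential scales [Sey, ENRS, BKS, BJS, Ana];
- sweep cuts and region growing [LR, GVY], and parametric flow [GGT].

Apart from linear programming and basic network flow theory, we prove everything that the main theorem uses.

### 1.5 Rest of the Paper

Section 2.1 fixes notation and Section 2.2 gives the linear program. Section 2.3 states the guarantees of the subroutines Hub and Layers, and derives Theorem 1.2 from them. Section 3 analyzes Hub. The appendix contains the analysis of Layers and the remaining short proofs.

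## 2 Algorithm Statement and Main Theorems

### 2.1 Notation

**Parameters.** Logarithms are to base 2. Let $J$ be the least integer with $2^{2^J}>n$, and put
$$\tau=2^{-J},\qquad\kappa=720J.$$
Then $1\le J\le\log\log n+1$ and $\tau<1/\log n$. We have not optimized constants.

**Cuts and partitions.** We set $c(u,v)=0$ for non-edges. For disjoint sets, $c(A,B)$ is the total capacity between them. For a partition $\mathcal P$ of a vertex set, $\mathcal P(v)$ is the part containing $v$, and $\mathrm{cut}(\mathcal P)$ is the total capacity between different parts. Empty parts are always dropped. A *weight* is a nonnegative function $\nu$ on vertices, and $\nu(A)=\sum_{v\in A}\nu(v)$.

**Metrics.** Metrics may have zero distances. For a metric $d$ on $X\subseteq V$, let
$$\mathrm{vol}(d)=\sum_{\{u,v\}\subseteq X}c(u,v)\,d(u,v),\qquad B(W,t)=\{v\in X:d(v,W)\le t\}.$$
By convention $B(\emptyset,t)=\emptyset$.

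**Definition 2.1 (Linked Weight).** Let $\rho$ be a nonnegative function on the edges of $G[S]$. A weight $\nu$ on $S$ is *$\rho$-linked in $S$* if the following holds for some probability distribution $\pi$ on $S$. For each $v$ with $\nu(v)>0$ there is a single-commodity flow $\phi_v$ in $G[S]$ that routes $\mathbf 1_v-\pi$, and
$$\sum_v\nu(v)\,|\phi_v(e)|\le\rho(e)\,c(e)\qquad\text{for every edge } e \text{ of } G[S].$$

**Basic facts.** The next two facts are proved in Section A.2. Paths of length zero are allowed.

**Fact 2.2 (Transfer).** *Let $\nu$ be $\rho$-linked in $S$. Suppose a family of positively weighted paths in $G[S]$ has total weight*

- *exactly $\nu'(v)$ ending at each vertex $v$,*
- *at most $\lambda\nu(u)$ starting at each vertex $u$, and*
- *at most $\sigma(e)c(e)$ passing through each edge $e$.*

*Then $\nu'$ is $(\lambda\rho+\sigma)$-linked in $S$.*

**Fact 2.3 (Sweep).** *For every metric $d$ on $X$ and every $W\subseteq X$,*
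$$\int_0^\infty c\big(B(W,t),\,X\setminus B(W,t)\big)\,dt\le\mathrm{vol}(d).$$

### 2.2 LP Formulation

For a constant $\lambda$, whether $\nu$ is $\lambda$-linked in $X$ is a linear feasibility problem in the variables $\pi$ and $\phi_v$. Its dual asks for a metric of small volume in which $\nu$ is far, on average, from every point. The proof is in Section A.2.

**Lemma 2.4 (Flow or Metric).** *Given $X$, a rational weight $\nu$ on $X$ and a rational $\lambda>0$, one can find in polynomial time either flows showing that $\nu$ is $\lambda$-linked in $X$, or a metric $d$ on $X$ with*
$$\sum_{v\in X}\nu(v)\,d(v,z)>\lambda\cdot\mathrm{vol}(d)\qquad\text{for all }z\in X.$$

### 2.3 Recursive Framework

**The Separator.** The first subroutine finds a balanced partition together with a flow certificate. It is analyzed in Section 3.

**Theorem 2.5 (Main Theorem on Hub).** *Given $S\subseteq V$ with $|S|\ge2$, Hub$(S)$ computes in polynomial time a partition $\mathcal Q$ of $S$ into parts of size at most $|S|/2$. It also computes flows showing that the weight*
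$$\mu(v)=c\big(v,\,S\setminus\mathcal Q(v)\big)$$
*is $\rho$-linked in $S$, where for every edge $e$ of $G[S]$ and either endpoint $u$ of $e$,*
$$\rho(e)\le2\kappa\log\frac{|S|}{|\mathcal Q(u)|}.$$

**The Layers.** The second subroutine connects the hub weight $\mu$ to the boundary weight $a$. It is analyzed in Section A.3.

**Lemma 2.6 (Layers).** *Given integer weights $\mu$ and $a$ on $S$, Layers$(S,\mu,a)$ computes in polynomial time a partition $\mathcal A$ of $S$, a function $\alpha:S\to[0,1]$ that is constant on each part of $\mathcal A$, and a weight $g$. With $y(v)=c(v,S\setminus\mathcal A(v))$, they satisfy:*

- **(L1)** $\alpha(v)a(v)\le g(v)\le(2\alpha(v)+\tau)\,a(v)$ *for all $v\in S$.*
- **(L2)** $\sum_{v\in S}(1-\alpha(v))\mu(v)+y(S)\le g(S)/4$.
- **(L3)** *If $\mu$ is $\rho$-linked in $S$, then $\mu+y+g$ is $\big(10\rho+18(J+1)\big)$-linked in $S$. The new flows are computable in polynomial time from the old ones.*

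**The Algorithm.** HubTree calls the procedure of Figure 1 on $V$. We call the sets on which the procedure is invoked *clusters*, and the parts of $\mathcal A$ *layers*. Both are nodes of the tree.

> **Build$(S)$**
> 1. Add $S$ to $\mathcal T$. If $|S|=1$, return.
> 2. Run Hub$(S)$ to obtain $\mathcal Q$ and $\mu$.
> 3. Let $a_S(v)=c(v,V\setminus S)$ for $v\in S$. Run Layers$(S,\mu,a_S)$ to obtain $\mathcal A$, $\alpha$ and $g$. Add every $A\in\mathcal A$ to $\mathcal T$.
> 4. Call Build on each nonempty set $A\cap Q$ with $A\in\mathcal A$ and $Q\in\mathcal Q$. These sets are the *subclusters* of $S$.
>
> *Figure 1: The HubTree algorithm.*

**Proof of Theorem 1.2.** The family $\mathcal T$ is laminar, and a subcluster has at most half the size of its cluster. So the height is at most $2\log n$ and the running time is polynomial.

By scaling, it suffices to consider a demand $D$ with
$$\|D(C)\|\le\partial C\qquad\text{for all }C\in\mathcal T,\tag{2.1}$$
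and to route it with congestion $O(J\log n)$. For a cluster $S$ let
$$\Lambda_S=4(1+\tau/2)^{\log|S|}.$$
Since $\tau<1/\log n$, we have $4\le\Lambda_S\le4\sqrt e<7$.

Working from the leaves upward, we construct for each cluster $S$ a *residue* $R_S:S\to\mathbb R^k$ and a flow in $G[S]$ that routes $D|_S-R_S$. We maintain the invariant
$$\|R_S(v)\|\le\Lambda_S\,a_S(v)\qquad\text{for all }v\in S.\tag{2.2}$$
For a singleton, take $R_S=D|_S$. Then (2.2) follows from (2.1). At the root, $a_V=0$ forces $R_V=0$, so the final flow routes $D$.

Now let $|S|\ge2$. Write $a=a_S$ and $\Lambda=\Lambda_S/(1+\tau/2)$. Then $\Lambda\ge4$, and $\Lambda_C\le\Lambda$ for every subcluster $C$. Let $R$ be the function on $S$ that equals $R_C$ on each subcluster $C$. A flow inside $C$ preserves the total on $C$, and each layer is a union of subclusters. Hence
$$R(A)=D(A)\qquad\text{for every }A\in\mathcal A.\tag{2.3}$$

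*Splitting the residue.* For $v$ in a subcluster $C$, put
$$R^{\rm out}(v)=\frac{a(v)}{a_C(v)}R(v),\qquad R^{\rm in}(v)=R(v)-R^{\rm out}(v).$$
Both are taken to be zero if $a_C(v)=0$, in which case $R(v)=0$. An edge from $v$ to $S\setminus C$ joins two parts of $\mathcal Q$ or two layers, so $0\le a_C(v)-a(v)\le\mu(v)+y(v)$. Therefore
$$\|R^{\rm out}(v)\|\le\Lambda a(v),\qquad\|R^{\rm in}(v)\|\le\Lambda\big(\mu(v)+y(v)\big).\tag{2.4}$$

*Collecting at the hub.* Vertex $v$ sends the vector
$$x(v)=R^{\rm in}(v)+\alpha(v)R^{\rm out}(v)=\alpha(v)R(v)+(1-\alpha(v))R^{\rm in}(v).$$
Let $h=\sum_{v\in S}x(v)$. For each layer $A$, (2.1) and (2.3) give $\|R(A)\|\le\partial A=a(A)+y(A)$. Since $\alpha$ is constant on layers,
$$
\begin{aligned}
\|h\|&\le\sum_v\alpha(v)\big(a(v)+y(v)\big)+\Lambda\sum_v(1-\alpha(v))\big(\mu(v)+y(v)\big)\\
&\le\sum_v\alpha(v)a(v)+\Lambda\Big(\sum_v(1-\alpha(v))\mu(v)+y(S)\Big)\\
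&\le\Big(1+\frac\Lambda4\Big)g(S)\;\le\;\frac\Lambda2\,g(S).
\end{aligned}
$$
The second line uses $\Lambda\ge1$. The third uses (L1), (L2) and $\Lambda\ge4$.

*Redistributing.* Vertex $v$ receives $r(v)=\frac{g(v)}{g(S)}h$. If $g(S)=0$, then $h=0$ and we put $r=0$. In both cases $\sum_v r(v)=h$ and $\|r(v)\|\le\frac\Lambda2g(v)$. Define
$$R_S=R-x+r=(1-\alpha)R^{\rm out}+r.$$
By (2.4) and (L1),
$$\|R_S(v)\|\le(1-\alpha(v))\Lambda a(v)+\frac\Lambda2\big(2\alpha(v)+\tau\big)a(v)=\Lambda_S\,a(v).$$
This is (2.2).

*Routing the exchange.* It remains to route $x-r$ inside $S$. By (2.4) and (L1),
$$\|x(v)-r(v)\|\le\Lambda(\mu+y+g)(v)+\frac\Lambda2g(v)\le11\,(\mu+y+g)(v).$$
Take the flows $\phi_v$ given by Theorem 2.5 and (L3), and set
$$f_S(e)=\sum_v\phi_v(e)\,\big(x(v)-r(v)\big).$$
Because $\sum_v(x(v)-r(v))=0$, the terms involving $\pi$ cancel and $f_S$ routes $x-r$. Adding $f_S$ to the flows of the subclusters gives a flow that routes $D|_S-R_S$. This completes the induction.

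*Congestion.* Fix an edge $e$ and an endpoint $u$ of it. Let $S$ be a cluster containing both endpoints of $e$, and let $C$ be its subcluster containing $u$. Then $C\subseteq\mathcal Q(u)$ and $\log(|S|/|C|)\ge1$. Hence
$$\frac{\|f_S(e)\|}{c(e)}\le11\big(10\rho(e)+18(J+1)\big)\le11\big(20\kappa+18(J+1)\big)\log\frac{|S|}{|C|}.$$
The clusters containing $u$ form a chain, so the logarithms telescope. The total congestion on $e$ is at most
$$11\big(20\kappa+18(J+1)\big)\log n=O(\log n\log\log n).$$

Finally, every operation above multiplies vectors by scalars that do not depend on $D$. So the flow is one linear map applied to each commodity. This map is built in $O(\log n)$ stages, each with rational coefficients of polynomial size, and is therefore computable in polynomial time. ∎

## 3 Proof of Main Theorem on Hub

Throughout this section $S$ is fixed and $s=|S|\ge2$.

### 3.1 Preliminaries

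We use region growing in the following form. The proof is in Section A.4.

**Lemma 3.1 (Region Growing).** *Let $d$ be a metric on $X$. Let $b\ge1$ be an integer, and let $W\subseteq X$ satisfy $1\le|W|<4^b$. Let $t\ge0$, $\Delta>0$ and $X'\subseteq B(W,t)$. In polynomial time one can find a partition $\mathcal P$ of $X'$ such that each part lies in $B(w,t+\Delta)$ for some $w\in W$, and*
$$\mathrm{cut}(\mathcal P)\le3b\cdot\mathrm{vol}(d)/\Delta.$$

The next lemma is our rounding step. In its second outcome all parts obey the same size bound, and the cost of the discarded sets carries no factor $b$.

**Lemma 3.2 (Heavy Ball or Single Scale).** *Let $d$ be a metric on $X\subseteq S$, where $|X|>s/2$, and let $\Delta>0$. In polynomial time one can find one of the following.*

1. *A point $z\in X$ with $|B(z,3J\Delta)|>s/2$.*
2. *An integer $b\ge1$, a splitting $X=X'\sqcup Z_1\sqcup Z_2$ with $|Z_1|,|Z_2|\le s/2$, and a partition $\mathcal P$ of $X'$ into parts of size at most $s/2^b$, such that*
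$$\mathrm{cut}(\{X',Z_1,Z_2\})\le\frac{2\,\mathrm{vol}(d)}\Delta,\qquad\mathrm{cut}(\mathcal P)\le\frac{3b\cdot\mathrm{vol}(d)}\Delta.$$

*Proof.* Put $t_j=3(J-j)\Delta$. For $j=J,J-1,\dots,0$ we try to construct a set of centers $W_j\subseteq X$ with
$$|W_j|<2^{2^j}\qquad\text{and}\qquad|B(W_j,t_j)|>s/2.\tag{3.1}$$
The set $W_J=X$ satisfies (3.1). If we reach $W_0$, it consists of a single point, and we have outcome 1.

Suppose we have $W_j$ for some $j\ge1$. Write $t=t_j$ and $b=2^{j-1}$, so that $|W_j|<4^b$. Start with $W'=\emptyset$ and all points unmarked. While some $w\in W_j$ has more than $s/2^b$ unmarked points in $B(w,t+2\Delta)$, add $w$ to $W'$ and mark that ball. At most $s$ points are ever marked, so at the end $|W'|<2^b=2^{2^{j-1}}$.

If $|B(W',t+3\Delta)|>s/2$, then $W_{j-1}=W'$ satisfies (3.1), and we continue.

Otherwise we produce outcome 2. By Fact 2.3 we can choose
$$\theta_1\in[t+2\Delta,\,t+3\Delta],\qquad\theta_2\in[t,\,t+\Delta]$$
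so that each of the sets $B(W',\theta_1)$ and $B(W_j,\theta_2)$ has capacity at most $\mathrm{vol}(d)/\Delta$ to the rest of $X$. Define
$$Z_1=B(W',\theta_1),\qquad X'=B(W_j,\theta_2)\setminus Z_1,\qquad Z_2=X\setminus(X'\cup Z_1).$$
Then $|Z_1|\le s/2$ by the case assumption. The set $Z_2$ is disjoint from $B(W_j,t)$, so $|Z_2|<s/2$ by (3.1). Every edge between two of the three sets crosses one of the two chosen sweep cuts, which gives the first bound.

Since $X'\subseteq B(W_j,t+\Delta)$, Lemma 3.1 gives a partition $\mathcal P$ of $X'$ that satisfies the second bound. Each of its parts lies in a ball $B(w,t+2\Delta)$ with $w\in W_j$. All marked points lie in $Z_1$, so the parts consist of unmarked points. By the stopping rule for $W'$, each part has at most $s/2^b$ points. ∎

### 3.2 Proof of Theorem 2.5

A *configuration* is a triple $(X,\mathcal P,b)$ in which $X\subseteq S$ has more than $s/2$ vertices, $b\ge1$ is an integer, and $\mathcal P$ is a partition of $X$ into parts of size at most $s/2^b$. Since parts are nonempty, $b\le\log s$. To a configuration we attach
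$$F=\mathrm{cut}(\mathcal P),\qquad\Gamma=c(X,S\setminus X),\qquad\Phi=\frac Fb+8\Gamma,$$
and the weight
$$\nu(v)=c\big(v,\,S\setminus\mathcal P(v)\big)\qquad(v\in X).$$
Note that $\nu(X)=2F+\Gamma$.

Let $\mathcal R$ be a partition of all of $S$ into parts of size at most $s/2$. To *restart from $\mathcal R$* means to move to the configuration $(S,\mathcal R,1)$, whose potential is $\mathrm{cut}(\mathcal R)$.

> **Hub$(S)$.** Begin with the configuration $(S,\text{singletons},1)$. Repeatedly perform the first step below that applies.
>
> 1. If $\Phi=0$, output $\mathcal Q=\mathcal P\cup\{S\setminus X\}$.
> 2. If $F\le\Gamma$, restart from $\mathcal P\cup\{S\setminus X\}$.
> 3. Apply Lemma 2.4 to $X$, $\nu$ and $\lambda=\kappa b$. If it returns flows, output $\mathcal Q=\mathcal P\cup\{S\setminus X\}$.
> 4. Otherwise scale the returned metric so that $\min_z\sum_v\nu(v)d(v,z)=\nu(X)$, and apply Lemma 3.2 with $\Delta=1/(6J)$.
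>    - **Case 1:** it returns a point $z$. Find $t\ge1/2$ such that $U=X\setminus B(z,t)$ satisfies $c(U,X\setminus U)<\nu(U)/(360b)$. Delete $U$ from $X$ and from the parts of $\mathcal P$.
>    - **Case 2:** it returns $(b',X',Z_1,Z_2,\mathcal P')$ with $|X'|>s/2$. Move to $(X',\mathcal P',b')$.
>    - **Case 3:** it returns such a tuple with $|X'|\le s/2$. Restart from $\{S\setminus X,Z_1,Z_2,X'\}$.
>
> *Figure 2: The Hub algorithm.*

We first check that every move is legal and decreases $\Phi$.

**Step 2.** All parts have size at most $s/2$, and the new potential is $F+\Gamma\le2\Gamma\le\Phi/4$.

**Step 4.** Here $F>\Gamma$, so $0<\nu(X)\le3F$. The strict inequality in Lemma 2.4 shows that the minimum over $z$ is positive, so the scaling is possible. After scaling,
$$\mathrm{vol}(d)<\frac{\nu(X)}{720Jb},\qquad\text{and hence}\qquad\frac{\mathrm{vol}(d)}\Delta<\frac F{40b}.\tag{3.2}$$

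- **Case 1.** Let $U_t=X\setminus B(z,t)$. By the scaling,
$$\int_{1/2}^\infty\nu(U_t)\,dt\ge\sum_v\nu(v)\Big(d(v,z)-\frac12\Big)\ge\frac{\nu(X)}2.$$
By Fact 2.3 and (3.2),
$$\int_{1/2}^\infty c(U_t,X\setminus U_t)\,dt<\frac{\nu(X)}{720b}.$$
So the required $t$ exists, and it can be found by trying the at most $s$ distinct sets $U_t$. The strict inequality forces $\nu(U)>0$, so $U\neq\emptyset$. Since $3J\Delta=1/2$, the set $X\setminus U\supseteq B(z,1/2)$ has more than $s/2$ vertices. The result is therefore a configuration.

  Let $F_U$ be the capacity of the edges counted in $F$ that have an endpoint in $U$. Let $\Gamma_U=c(U,S\setminus X)$. Then $\nu(U)\le2F_U+\Gamma_U$. The potential changes by
$$-\frac{F_U}b-8\Gamma_U+8\,c(U,X\setminus U)\;\le\;-\frac{\nu(U)}{2b}+\frac{\nu(U)}{45b}\;<\;0.$$
Also, $F/b$ does not increase.

- **Case 2.** By Lemma 3.2 and (3.2), the new quantities satisfy
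$$\frac{F'}{b'}\le\frac3{40}\cdot\frac Fb,\qquad\Gamma'\le\Gamma+\frac2{40}\cdot\frac Fb.$$
Hence $\Phi'\le\frac{19}{40}\cdot\frac Fb+8\Gamma<\Phi$.

- **Case 3.** All four sets have size at most $s/2$. The new potential is at most $\Gamma+\frac2{40}\cdot\frac Fb\le\Phi/8$.

**Running time.** Let $M\geq 1$ be the total capacity of $G$. Initially $\Phi\le M$. Capacities are integers and $b\le\log s$, so each of $\Phi$ and $F/b$ is either zero or at least $1/\log s$. The potential never increases, and a restart divides it by at least 4. So there are $O(\log(Ms))$ restarts.

Between restarts, $X$ never grows and $F/b$ never increases. Case 1 shrinks $X$, so it occurs at most $s$ times. Case 2 requires $F>0$ and at least halves $F/b$, so it occurs $O(\log(Ms))$ times. Each iteration takes polynomial time, and therefore so does Hub.

**The output.** All parts of $\mathcal Q$ have size at most $s/2$. If Hub stops in Step 1, then $\mu=0$ and there is nothing more to prove.

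Suppose it stops in Step 3. Then $\nu$ is $\kappa b$-linked in $X$. We have $\mu=\nu$ on $X$, and $\mu(v)=c(v,X)$ for $v\in S\setminus X$. Apply Fact 2.2 to the following paths:

- a path of length zero and weight $\nu(v)$ at each $v\in X$;
- each edge $e$ from $X$ to $S\setminus X$, as a path of weight $c(e)$.

The weight starting at any $u\in X$ is at most $2\nu(u)$, and no path starts outside $X$. So $\mu$ is $\rho$-linked in $S$, where
$$\rho(e)=\begin{cases}2\kappa b&\text{if both endpoints of } e \text{ are in }X,\\ 1&\text{if exactly one is},\\ 0&\text{otherwise.}\end{cases}$$
Finally, $\log(s/|\mathcal Q(u)|)$ is at least $b$ for $u\in X$, and at least 1 for every $u\in S$. This gives the stated bound on $\rho$. ∎

## A Appendix

### A.1 Proof of Corollary 1.3

(1) Take a set of tree edges that separates $U$ from the other leaves. Each edge of $G$ leaving $U$ also leaves the set below one of these tree edges. So their total capacity is at least $\partial U$.

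For the upper bound, take a maximum flow in $\mathcal T$ from $U$ to the other leaves. It defines a single-commodity demand $D$ with $\mathrm{cong}_{\mathcal T}(D)\le1$, and $D(U)$ equals the minimum cut in $\mathcal T$. This demand can be routed in $G$ with congestion $q$, so $D(U)\le q\cdot\partial U$.

(2) Every cut $U$ satisfies $\|D(U)\|/\partial U\le\mathrm{cong}_G(D)\le q\cdot\mathrm{cong}_{\mathcal T}(D)$. Take the set $C$ that attains $\mathrm{cong}_{\mathcal T}(D)$.

(3) Route each pair $(u,v)$ by the image of $\mathbf 1_u-\mathbf 1_v$ under the linear map. Regard a traffic matrix as a demand $D$ with one commodity per pair. Its congestion is then at most $q\cdot\mathrm{cong}_{\mathcal T}(D)\le q\cdot\mathrm{cong}_G(D)$. ∎

### A.2 Proof of Basic Lemmata

*Proof of Fact 2.2.* Consider a path $P$ of weight $w_P$ from $u$ to $v$. Then $\nu(u)>0$. Let $\psi_P$ be the unit flow along $P$ from $v$ back to $u$, plus $\phi_u$. It routes $\mathbf 1_v-\pi$. Let $\phi'_v$ be the weighted average of $\psi_P$ over the paths ending at $v$. Then
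$$\sum_v\nu'(v)|\phi'_v(e)|\le\sum_Pw_P|\psi_P(e)|\le\sigma(e)c(e)+\lambda\sum_u\nu(u)|\phi_u(e)|\le\big(\sigma(e)+\lambda\rho(e)\big)c(e).\qquad∎$$

*Proof of Fact 2.3.* The case $W=\emptyset$ is trivial. Otherwise an edge $uv$ is cut for $t$ in an interval of length $|d(u,W)-d(v,W)|\le d(u,v)$. ∎

*Proof of Lemma 2.4.* Let the flows $\phi_v$ use all pairs of $X$, with capacity zero on non-edges. Let $\mathcal K$ be the set of vectors $x$, indexed by pairs, for which some choice of $\pi$ and $(\phi_v)$ satisfies $\sum_v\nu(v)|\phi_v(e)|\le x_e$ for all $e$. This is a nonempty polyhedron with a linear description of polynomial size in the variables $x,\pi,\phi$ and auxiliary variables for the absolute values. It is closed under increasing coordinates. The weight $\nu$ is $\lambda$-linked exactly when $\lambda c\in\mathcal K$.

If $\lambda c\notin\mathcal K$, linear programming duality yields in polynomial time a vector $\ell\ge0$ with $\langle\ell,x\rangle>\lambda\langle\ell,c\rangle$ for all $x\in\mathcal K$. Let $d$ be the shortest-path metric of $\ell$ on the complete graph on $X$. Then $\mathrm{vol}(d)\le\langle\ell,c\rangle$. For any $z$, take $\pi=\mathbf 1_z$ and send each $\phi_v$ along a shortest path. The resulting load vector $x$ lies in $\mathcal K$, and $\langle\ell,x\rangle=\sum_v\nu(v)d(v,z)$. ∎

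### A.3 Proof of Lemma 2.6

**The procedure.** Let $K=16(J+1)$. Form a network on $S$ with an added source and sink.

- The source has an arc of capacity $8\mu(v)$ to each $v\in S$.
- Each edge $e$ of $G[S]$ may carry up to $Kc(e)$ in either direction.
- In stage $j$, each $v\in S$ has an arc of capacity $2^{-j}a(v)$ to the sink.

Start with the zero flow and run the stages in the order $j=J,J-1,\dots,0$, so that the sink capacities increase. In each stage, augment the current flow to a maximum flow along shortest augmenting paths. Let $N_j\subseteq S$ be the set of vertices reachable from the source in the residual network at the end of stage $j$. Let $g(v)$ be the final flow from $v$ to the sink. The final flow has value $g(S)$.

**The sets are nested.** At the end of stage $j$, no residual arc leads from the source or from $N_j$ into $S\setminus N_j$. Raising the sink capacities creates no such arc. While there is no such arc, an augmenting path visits only vertices of $N_j$ between the source and the sink, so augmenting along it creates none either. The property therefore persists to the end. This has three consequences.

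- (a) $N_0\subseteq N_1\subseteq\dots\subseteq N_J$.
- (b) In the final flow, every edge from $N_j$ to $S\setminus N_j$ is saturated in that direction. So is every source arc into $S\setminus N_j$.
- (c) If $v\notin N_j$, the flow on its sink arc does not change after stage $j$. Hence $g(v)\le2^{-j}a(v)$.

If $v\in N_j$, its sink arc is saturated at the end of stage $j$. Augmentation never decreases the flow on a sink arc, so $g(v)\ge2^{-j}a(v)$.

Define the layers, from the inside out, and the values of $\alpha$ on them by
$$\alpha=1\text{ on }N_0,\qquad\alpha=2^{-j}\text{ on }N_j\setminus N_{j-1}\ \ (1\le j\le J),\qquad\alpha=0\text{ on }S\setminus N_J.$$

**Property (L1).** On $N_0$ we have $g=a$. On $N_j\setminus N_{j-1}$ we have $2^{-j}a\le g\le2^{-(j-1)}a$. On $S\setminus N_J$ we have $0\le g\le\tau a$.

**Property (L2).** By (b), $8\mu(S\setminus N_0)\le g(S)$. Since $\alpha=1$ on $N_0$,
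$$\sum_v(1-\alpha(v))\mu(v)\le g(S)/8.$$
Decompose the final flow into source-sink paths and cycles. By (b), each edge $e$ between two layers carries $Kc(e)$ units outward. So no cycle uses such an edge, and each path uses at most $J+1$ of them. Thus $K\cdot\mathrm{cut}(\mathcal A)\le(J+1)\,g(S)$, and
$$y(S)=2\,\mathrm{cut}(\mathcal A)\le g(S)/8.$$
Adding the two bounds gives (L2).

**Property (L3).** Remove the source arc and the sink arc from each path of the decomposition. Consider the following family:

- the resulting paths, with their flow values as weights;
- for each such path $P$ and each edge of $P$ between two layers, the two prefixes of $P$ that end at the endpoints of that edge, each with $1/K$ times the weight of $P$;
- a path of length zero and weight $\mu(v)$ at each $v$.

The three groups put weight $g(v)$, $y(v)$ and $\mu(v)$, respectively, on paths ending at $v$. The prefixes of $P$ together weigh at most $2(J+1)/K=1/8$ times the weight of $P$. So the weight starting at $u$ is at most $\frac98\cdot8\mu(u)+\mu(u)=10\mu(u)$. The weight passing through $e$ is at most $\frac98Kc(e)=18(J+1)\,c(e)$. Fact 2.2 now gives (L3). ∎

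### A.4 Proof of Lemma 3.1

Let $\lambda=3b/(2\Delta)$ and $v_0=\mathrm{vol}(d)/|W|$. Process the centers $w\in W$ one at a time, and let $U\subseteq X'$ be the set of points not yet assigned to a part. For $\theta\in[t,t+\Delta]$ put
$$B_\theta=U\cap B(w,\theta),\qquad\chi(\theta)=c(B_\theta,U\setminus B_\theta).$$
Let $m(\theta)$ be the sum of $c(e)d(e)$ over the edges of $G[U]$ with an endpoint in $B_\theta$. We claim that some $\theta$ satisfies
$$\chi(\theta)\le\lambda\big(v_0+m(\theta)\big).\tag{A.1}$$

If $\mathrm{vol}(d)=0$, then $\chi=0$ and the claim is clear. Otherwise let $\Psi(\theta)=v_0+\int_t^\theta\chi$. As in Fact 2.3, $\Psi(\theta)\le v_0+m(\theta)$. If (A.1) failed for every $\theta$, then $\Psi'\ge\lambda\Psi$ at all but finitely many points. This would give
$$\Psi(t+\Delta)\ge e^{3b/2}v_0>4^bv_0\ge(|W|+1)v_0=v_0+\mathrm{vol}(d),$$
which contradicts $m\le\mathrm{vol}(d)$.

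Find a set $B_\theta$ satisfying (A.1) by trying the at most $|U|+1$ distinct ones. Make it a part and remove it from $U$. Since $X'\subseteq B(W,t)$, every point is eventually assigned. Each edge contributes to $m(\theta)$ for at most one chosen part. Summing (A.1) over the centers gives
$$\mathrm{cut}(\mathcal P)\le\lambda\big(|W|v_0+\mathrm{vol}(d)\big)=3b\cdot\mathrm{vol}(d)/\Delta.\qquad∎$$
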